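# Low Mach and low Froude number limit for all-time solutions of the vacuum free boundary problem of the 3-D compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional layer of viscous isentropic gas under gravity, between a no-slip bottom and a physical vacuum boundary, with Mach and Froude numbers equal to $\epsilon$. For every $\gamma>1$ we prove that small "ill-prepared" data, without symmetry, generate all-time solutions. The smallness threshold, the estimates and the decay rates are independent of $\epsilon\in(0,1]$. As $\epsilon\to0$ the solutions converge to a solution of the anelastic Navier–Stokes equations with degenerate density and free slip on the vacuum boundary. A nonlinear layer of thickness $\epsilon^{2(\gamma-1)/\gamma}$ forms at this boundary. For $\gamma<2$ we derive its equation and the leading term of the free surface. The surface can move by much more than $\epsilon$ even when the initial density is exactly hydrostatic.

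## 1. Introduction

Write $x=(x',y)$, where $x'\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $y=x_3$ is the depth. The gas fills $\Omega(t)=\{\zeta^\epsilon(t,x')<y<1\}$ and satisfies

$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0&\text{in }\Omega(t),\\
\rho(u_t+u\cdot\nabla u)+\epsilon^{-2}\nabla p=\operatorname{div}\mathbb S(\nabla u)+\epsilon^{-2}\rho e_3&\text{in }\Omega(t),\\
\rho=0,\quad \mathbb S(\nabla u)\mathbf n=0,\quad \zeta^\epsilon_t+u_h\cdot\nabla_h\zeta^\epsilon=u_3&\text{on }\{y=\zeta^\epsilon\},\\
u=0&\text{on }\{y=1\}.
\end{cases}\tag{1.1}
$$

Here $\mathbb S(A)=\mu(A+A^T)+\lambda(\operatorname{tr}A)I$, with constants $\mu>0$ and $2\mu+3\lambda>0$. We put $\nu=2\mu+\lambda$ and $\alpha=1/(\gamma-1)$, and normalize $p=\rho^\gamma/(\alpha+1)$. The steady state is then
$$\bar\rho=y^\alpha,\qquad u=0\qquad\text{in }\Omega=\mathbb T^2\times(0,1).$$
The expected limit as $\epsilon\to0$ is the anelastic system

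$$
\bar\rho(u_t+u\cdot\nabla u)+\bar\rho\nabla\pi=\operatorname{div}\mathbb S(\nabla u),\qquad \operatorname{div}(\bar\rho u)=0\quad\text{in }\Omega. \tag{1.2}
$$

On fixed domains with positive equilibrium density, this limit was justified for weak solutions by Masmoudi [15] and by Feireisl, Málek, Novotný and Straškraba [7]. It was recently justified for local strong solutions by Ou and Wang [19]. Density-dependent viscosities are treated in [3, 6]. Liu and Titi [12] studied (1.2) itself with a physical vacuum profile. For a free surface, Masmoudi, Rousset and Sun [16] proved the low Mach number limit locally in time, with positive density, slightly well-prepared data and no strong stratification.

For fixed $\epsilon$, the three-dimensional vacuum problem is locally well posed [8]. The global theories [9, 20] require positive density at the surface, while those with vacuum [4, 14] assume symmetry.

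The closest result is that of Ou [18]. He solved the one-dimensional version of (1.1) for large data, uniformly in $\epsilon$, and observed that his method does not directly handle the geometry of a multi-dimensional boundary. In one dimension the constraint in (1.2) forces $u=0$, so the limit is the steady state. To our knowledge, no nontrivial anelastic flow has been derived from the viscous vacuum free boundary problem. We do so in three dimensions and for all time. Unlike [18], we need the data to be small.

There are three difficulties.

1. The limit flow moves particles by a distance of order one, so differentiation in Lagrangian coordinates produces commutators of size $1/\epsilon$. We parametrize $\Omega(t)$ instead by the optimal transport map from $\bar\rho$ to $\rho$. This removes the anelastic motion from the coordinates and loses no derivative.
2. The density relaxes at a rate comparable to $y^{\alpha+1}/\epsilon^2$, which degenerates at the vacuum. Its relative perturbation does not tend to zero in a thin layer, and this layer shrinks as time grows. One weight, $\Lambda$ below, describes both effects.
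3. With a no-slip wall and ill-prepared data, we have no uniform bound for $\partial_yu$ in $L^\infty$. The one term that would need it is removed by correcting the test function.

Several ingredients come from earlier work. The coordinates rest on Brenier's polar factorization [2]; related decompositions appear in singular limits in [5, 13]. Vertical integration of the momentum equation and the displacement multiplier follow [11, 14, 18]. The damping of normal derivatives of the density goes back to [17], and conormal norms containing $\epsilon\partial_t$ are used in [16]. The corrected test function is a partial form of Alinhac's good unknown [1]. The use of two energy levels follows Guo and Tice [10].

Section 2 reformulates the problem and states the results. Section 3 contains preliminaries, Section 4 the uniform estimates, Section 5 the singular limit, and Section 6 the local theory.

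**Notations.**

1) The constants in $\lesssim$ and $\sim$, and $c,C>0$, depend only on $\gamma,\mu,\lambda$ and on $\beta,n$ fixed below. They never depend on $\epsilon$ or on time.

2) $\|\cdot\|$ is the norm of $L^2(\Omega)$, and $\int$ without limits is over $\Omega$. The subscript $h$ denotes horizontal components, derivatives or variables, and $(\nabla F)_{il}=\partial_lF_i$.

3) $\ell(\cdots)$ denotes linear combinations, with constant coefficients, of the entries of its arguments.

## 2. Reformulation and main results

We look for a map $\eta=\mathrm{id}+\xi:\Omega\to\Omega(t)$ with $\rho\circ\eta=\bar\rho/J$, where $J=\det\nabla\eta$. Set $v=u\circ\eta$ and define $w$ by $\eta_t+w\cdot\nabla\eta=v$. Then $D_t=\partial_t+w\cdot\nabla$ is the material derivative. Since $D_tJ=J((\operatorname{div}u)\circ\eta-\operatorname{div}w)$, the continuity equation becomes $\operatorname{div}(\bar\rho w)=0$.

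Lagrangian coordinates correspond to $w=0$. We require instead that $\xi$ be a gradient. For planar flows the two choices agree. Put

$$
a(y)=\frac{y^{\alpha+1}}{\alpha\epsilon^2},\qquad \mathfrak dF=\bar\rho^{-1}\operatorname{div}(\bar\rho F)=\operatorname{div}F+\frac{\alpha F_3}{y}. \tag{2.1}
$$

Let $P$ be the orthogonal projection of $L^2(\bar\rho\,dx)$ onto the orthogonal complement of $\nabla H^1(\Omega)$. We use the following classes of $H^1$ fields.

- $w$ is *anelastic* if $Pw=w$, that is, $\mathfrak dw=0$ and $w_3|_{y=1}=0$. Then $w_3/y\in L^2$, so $w_3|_{y=0}=0$ as well.
- $X$ is *potential* if $X=\nabla\psi$ and $X_3|_{y=1}=0$.
- $V$ consists of the fields vanishing on $\{y=1\}$, and $V_0$ of its anelastic elements.

Problem (1.1) takes the form

$$
D_t\xi=v-w,\qquad \bar\rho D_tv=\operatorname{div}\Theta,\qquad \Theta e_3|_{y=0}=0, \tag{2.2}
$$

with $\xi$ potential, $v\in V$ and $w$ anelastic. Here

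$$
\Theta=\Sigma+\frac a\gamma\big(I-J^{-\gamma}\operatorname{cof}\nabla\eta\big),\qquad \Sigma=\mathbb S\big(\nabla v(\nabla\eta)^{-1}\big)\operatorname{cof}\nabla\eta . \tag{2.3}
$$

When $|\nabla\xi|$ is small, $\eta$ is bi-Lipschitz and a solution of (2.2) gives a solution of (1.1). The pressure and gravity forces are

$$
\operatorname{div}(\Theta-\Sigma)=-\epsilon^{-2}\bar\rho\,(\nabla\eta)^{-T}\nabla\vartheta,\qquad \vartheta=yJ^{-1/\alpha}-\eta_3 . \tag{2.4}
$$

Taylor expansion gives $\Theta=\mathbb S(\nabla v)+\Theta_1+G$, where

$$
\Theta_1=\frac a\gamma\big((\gamma-1)\operatorname{div}\xi\,I+\nabla\xi^T\big),\qquad G=M_1(\nabla\xi)\nabla v+aM_2(\nabla\xi). \tag{2.5}
$$

The functions $M_1,M_2$ are smooth and vanish at $0$ to first and second order respectively. One computes $\operatorname{div}\Theta_1=(a/y)\nabla(y\,\mathfrak d\xi)$. With $\tilde G=G-\bar\rho v\otimes w$, the momentum equation and its boundary condition therefore read

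$$
\int\bar\rho v_t\cdot\varphi+\int a\,\mathfrak d\xi\,\mathfrak d\varphi+\int(\mathbb S(\nabla v)+\tilde G):\nabla\varphi=0,\qquad\varphi\in V. \tag{2.6}
$$

Since $\xi$ and $\xi_t$ are gradients, we also have

$$
w=P(v-w\cdot\nabla\xi),\qquad \operatorname{curl}w=\operatorname{curl}v-\sum_i\nabla w_i\times\partial_i\xi . \tag{2.7}
$$

**Notations.** Fix $\beta\in(1,2-1/\gamma)$ and an integer $n\ge14$ so large that
$$\beta':=\beta\,\frac{n-13}{n-7}>1.$$
Put $k=2n-10$, $m=n-3$ and $r=n-4$. Let
$$
\tau=1+t,\quad \Lambda=(1+a\tau)^{1/2},\quad Z_0=\epsilon\partial_t,\quad Z^I=Z_0^{i_0}\partial_1^{i_1}\partial_2^{i_2},\quad N=y\partial_y .
$$
Let $W=(w_h,w_3/y)$, so that $w\cdot\nabla=W\cdot(\nabla_h,N)$. Define the pointwise quantities
$$
\langle F\rangle_j=\sum_{|I|\le j}|Z^IF|,\qquad [F]_j=\sum_{|I|+l\le j}\Lambda^{-l}|Z^IN^lF|,\qquad |F|_j=\langle F\rangle_j+[NF]_{j-1}.
$$
Thus in $|F|_j$ each factor $N$ after the first carries a weight $\Lambda^{-1}$. Set
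$$
\begin{aligned}
B_j&=|\nabla v|_j+|\nabla w|_j+\Lambda(\langle v\rangle_j+\langle W\rangle_j),\\
g(t)&=\sup_\Omega\big(\Lambda^{-1}B_n+\tau^{-1}\Lambda|\nabla\xi|_n\big)+\|\langle\nabla v\rangle_n\|+\|\langle\nabla w\rangle_n\|,\\
E_j&=\|\bar\rho^{1/2}\langle v\rangle_j\|^2+\tau^{-1}\|\Lambda\langle\nabla\xi\rangle_j\|^2,\qquad
D_j=\|\langle\nabla v\rangle_j\|^2+\tau^{-2}\|\Lambda\langle\nabla\xi\rangle_j\|^2,\\
\mathcal E&=E_k+\tau^{-1}\||\nabla\xi|_k\|^2,\qquad
\mathcal D=D_k+\tau^{-2}\|\Lambda|\nabla\xi|_k\|^2+\|\Lambda^{-1}B_k\|^2 .
\end{aligned}
$$
Let $\|\cdot\|_*$ be the norm of the sum space $L^\infty(0,T)+L^2(0,T;dt/\tau)$. The high-order, low-order and pointwise energies are
$$
\mathcal H=\sup_{[0,T]}\mathcal E+\int_0^T\mathcal D\,dt,\qquad
\mathcal L=\sup_{[0,T]}\tau^\beta E_m+\int_0^T\tau^\beta D_m\,dt,\qquad
\mathcal P=\sup_{[0,T]\times\Omega}|\nabla\xi|_n^2+\|\tau g\|_*^2 .
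$$
A *solution on $[0,T]$* is a triple $(\xi,v,w)$ solving (2.2) with $\mathcal H+\mathcal P<\infty$. It is classical inside $\Omega$, and Lipschitz in $x$ up to the boundary.

We call $(\xi_0,v_0)$ *admissible* if the usual compatibility conditions hold. Precisely, there must be polynomials in $t$, denoted $(\xi,v,w)$, such that:

- $\xi$ is potential, $v\in V$, $w$ is anelastic, and $(\xi,v)|_{t=0}=(\xi_0,v_0)$;
- $|\nabla\xi|_k$, $|\nabla v|_k$ and $|\nabla w|_k$ are bounded on $[0,1]\times\Omega$;
- the equations $D_t\xi=v-w$ and (2.6) hold at $t=0$, together with their first $k-1$ time derivatives.

The size of the datum is
$$
\mathcal I=\Big(\mathcal E+\sup_\Omega\Lambda^2|\nabla\xi|_n^2+\epsilon g^2\Big)\Big|_{t=0}.
$$

**Theorem 2.1** (Local existence). *There is $\kappa_0>0$, independent of $\epsilon$, with the following properties.*

*(i) An admissible datum with $|\nabla\xi|_n\le\kappa_0$ at $t=0$ generates a solution on some interval $[0,T]$.*

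*(ii) A solution on $[0,T_0]$ with $|\nabla\xi|_n\le\kappa_0$ is the only solution with its datum, and it extends beyond $T_0$. The quantity $\mathcal H+\mathcal L+\mathcal P$ is continuous in $T$.*

**Theorem 2.2** (Uniform estimates and global existence for "ill-prepared" data). *Let $\gamma>1$. There are $\mathcal I_0,C>0$ such that, for every $\epsilon\in(0,1]$, each admissible datum with $\mathcal I\le\mathcal I_0$ generates a unique solution for all $t\ge0$, and*

$$
\mathcal H+\mathcal L+\mathcal P\le C\mathcal I\qquad\text{for all }T. \tag{2.8}
$$

*In particular,*

$$
\int\Big(\bar\rho|v|^2+\frac{\bar\rho^\gamma}{\epsilon^2}|\nabla\xi|^2\Big)\le C\mathcal I(1+t)^{-\beta},\qquad \int_0^\infty(1+t)^\beta\|v\|_{H^1}^2\,dt\le C\mathcal I. \tag{2.9}
$$

*Moreover, at all points and all times,*

$$
|\nabla\xi|\le C\mathcal I^{1/2}(1+a)^{-1/2},\qquad |\zeta^\epsilon|\le C\mathcal I^{1/2}\times
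\begin{cases}\epsilon^{2(\gamma-1)/\gamma},&\gamma<2,\\ \epsilon(1+|\log\epsilon|),&\gamma=2,\\ \epsilon,&\gamma>2.\end{cases} \tag{2.10}
$$

The range of $\beta$ is the one obtained in one dimension in [18]. The next statement gives explicit data to which the theorem applies.

**Proposition 2.3.** *For each compact $K\subset\Omega$ there are $M$ and $C_K$ with the following property. If $\Psi$ and $v_0$ are supported in $K$ and small in $C^M$, then $(\epsilon\nabla\Psi,v_0)$ is admissible for every $\epsilon\in(0,1]$, and $\mathcal I\le C_K\|(\Psi,v_0)\|_{C^M}^2$.*

No condition is imposed on $\operatorname{div}(\bar\rho v_0)$. For these data $\rho_0-\bar\rho=O(\epsilon)$, and $v_t$ is in general of size $1/\epsilon$.

**Theorem 2.4** (Singular limit). *Take admissible data with $\mathcal I\le\mathcal I_0$ and $v_0^\epsilon\rightharpoonup u_0$ in $L^2(\bar\rho\,dx)$. Extend the densities by zero. Then, as $\epsilon\to0$,*
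$$
\rho^\epsilon\to\bar\rho\ \text{ uniformly},\qquad v^\epsilon\rightharpoonup u\ \text{ in }L^2(0,\infty;H^1),\qquad w^\epsilon\to u\ \text{ in }L^2(0,\infty;L^3),
$$
*and $\rho^\epsilon u^\epsilon\to\bar\rho u$ in distributions. The limit $u\in L^2(0,\infty;V_0)$ satisfies, for all $\varphi\in V_0$,*

$$
\frac d{dt}\int\bar\rho u\cdot\varphi+\int(\mathbb S(\nabla u)-\bar\rho u\otimes u):\nabla\varphi=0,\qquad \int\bar\rho\,(u(0)-u_0)\cdot\varphi=0. \tag{2.11}
$$

*It is the only such field with $\bar\rho^{1/2}u$ small in $L^\infty_tL^2_yL^\infty_h$.*

*Suppose in addition that the data are "well-prepared": $\|a^{1/2}\nabla\xi_0^\epsilon\|\to0$, and $v_0^\epsilon$ converges strongly in $L^2(\bar\rho\,dx)$ to an element of the closure of $V_0$. Then $v^\epsilon\to u$ strongly in $L^2(0,\infty;H^1)$.*

Equation (2.11) is the weak form of (1.2), with $u=0$ at the bottom and with $u_3=0$, $\partial_yu_h=0$ at $y=0$.

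**Theorem 2.5** (The vacuum layer). *In Theorem 2.4, let $1<\gamma<2$ and $\sup|\nabla\xi_0^\epsilon|\to0$. Put*
$$\delta=\epsilon^{2(\gamma-1)/\gamma},\qquad b=u_h|_{y=0},\qquad d=\operatorname{div}_hb,\qquad c_*=\frac{\gamma-1}{\gamma}-\frac\lambda\nu .$$
*Then $J^\epsilon(t,x',\delta z)\to\mathcal J(t,x',z)$ locally uniformly in $t\ge0$, $z>0$, where $\mathcal J$ is the solution of*

$$
\Big(\partial_t+b\cdot\nabla_h-\frac{d}{\alpha+1}z\partial_z\Big)\log\mathcal J=c_*d+\frac{z^{\alpha+1}}{(\alpha+1)\nu}\big(\mathcal J^{-\gamma}-1\big),\qquad \mathcal J|_{t=0}=1. \tag{2.12}
$$

*The free surface satisfies*
$$\delta^{-1}\zeta^\epsilon\to\zeta:=\int_0^\infty(1-\mathcal J)\,dz\qquad\text{locally uniformly in }(t,x').$$
*One has $\zeta\equiv0$ if and only if $c_*d\equiv0$. If $\lambda\ne2\mu(\gamma-1)$, then $\zeta\not\equiv0$ for some arbitrarily small data with $\rho_0=\bar\rho$ and $v_0\in C_c^\infty(\Omega)$ anelastic and independent of $\epsilon$.*

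**Remark 2.6.** The first rate for $\zeta^\epsilon$ in (2.10) is therefore sharp whenever $\lambda\neq2\mu(\gamma-1)$. For $\gamma=7/5$ the surface moves by $\epsilon^{4/7}$. The layer is driven by the horizontal divergence of the limit flow, which is absent in one dimension.

## 3. Preliminaries

Korn's inequality gives $\int\mathbb S(\nabla\varphi):\nabla\varphi\gtrsim\|\varphi\|_{H^1}^2$ on $V$. Sobolev's inequality in $x'$ and in $y$ gives

$$
\|F\|_{L^2_yL^\infty_h}\lesssim\|\langle F\rangle_2\|,\qquad \|F\|_{L^\infty_yL^2_h}\lesssim\|F\|_{H^1},\qquad \sup_\Omega|F|\lesssim\|\langle F\rangle_2\|+\|\langle\partial_yF\rangle_2\|. \tag{3.1}
$$

The fields $Z^I$ and $N$ commute. Each of $\langle\cdot\rangle$, $[\cdot]$ and $|\cdot|$ satisfies the product rule
$$|FH|_j\lesssim|F|_{\lfloor j/2\rfloor}|H|_j+|F|_j|H|_{\lfloor j/2\rfloor}$$
and the corresponding rule for compositions. Powers of $y$ may be taken out of them, up to constants.

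On a time interval of length one, for $m<j<k$, $R\ge1$ and $p\in\{2,\infty\}$, we have

$$
\|\langle F\rangle_j\|_{L^p_tL^2}\lesssim R^{j-m}\|\langle F\rangle_m\|_{L^p_tL^2}+R^{j-k}\|\langle F\rangle_k\|_{L^p_tL^2}. \tag{3.2}
$$

To see this, mollify in $(t/\epsilon,x')$ at scale $1/R$, using kernels that are one-sided in time and have vanishing moments. The constant is uniform because the rescaled interval has length at least one.

**Lemma 3.1** (Anelastic fields). *If $F,\operatorname{curl}F\in L^2$, then $F-PF\in\nabla H^1$ and*

$$
\|PF\|_{H^1}\lesssim\|\operatorname{curl}F\|+\Big|\int F_h\Big|. \tag{3.3}
$$

*Every anelastic $w$ satisfies*

$$
\begin{gathered}
\bar\rho w_3=-\int_0^y\bar\rho\operatorname{div}_hw_h\,dy',\qquad \alpha W_3=-\operatorname{div}w,\qquad \partial_yw_3=-\alpha W_3-\operatorname{div}_hw_h,\\
NW_3=-(\alpha+1)W_3-\operatorname{div}_hw_h,\qquad N\partial_yw_3=\ell(\nabla w,y\nabla_h\nabla w).
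\end{gathered}\tag{3.4}
$$

*Consequently,*

$$
|\nabla w|_j\lesssim\langle\nabla w\rangle_j+|\operatorname{curl}w|_j,\qquad \langle W_3\rangle_j+\langle\partial_yw_3\rangle_j\lesssim\sup_\Omega\langle\nabla_hw\rangle_j . \tag{3.5}
$$

*An anelastic field that is orthogonal in $L^2(\bar\rho\,dx)$ to all anelastic fields in $C_c^\infty(\Omega)$ is zero.*

**Proof.** Let $\omega=\partial_yF_h-\nabla_hF_3$. We solve for $w_3\in H^1_0$ the problem
$$
\int\nabla w_3\cdot\nabla\phi+\alpha\int\frac{w_3\,\partial_y\phi}{y}=-\int\omega\cdot\nabla_h\phi,\qquad\phi\in H_0^1 .
$$
The form is bounded by Hardy's inequality. It is coercive because $\int\phi\,\partial_y\phi/y=\frac12\int\phi^2/y^2$. The solution has zero horizontal mean.

Define $w_h$ by $\operatorname{div}_hw_h=-\partial_yw_3-\alpha w_3/y$, with the same horizontal curl and horizontal mean as $F_h$. Then $\partial_yw_h-\nabla_hw_3=\omega$, since both sides have the same horizontal divergence, curl and mean. Thus $w$ is anelastic, it obeys the bound in (3.3), and $F-w$ is a gradient. Hence $w=PF$.

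The identities (3.4) follow from $\mathfrak dw=0$ and $NW_3=\partial_yw_3-W_3$. For (3.5), use induction on the number of factors $N$. The entries $\nabla_hw$ are handled by $N\nabla_h=y\nabla_h\partial_y$, the entries $\partial_yw_h$ by the curl, and $\partial_yw_3$ by (3.4).

Finally, a field as in the last assertion is a gradient by de Rham's theorem. Being anelastic, it vanishes. ∎

**Lemma 3.2** (Potential fields). *If $X$ is potential, then $\|X\|\lesssim\|\nabla X\|$ and*

$$
\|a^{1/2}X/y\|+\epsilon^{-1}\|\bar\rho^{1/2}X\|_{L^\infty_yL^2_h}\lesssim\|a^{1/2}\nabla X\|\sim\|a^{1/2}\mathfrak dX\|. \tag{3.6}
$$

*There is a linear map $\mathcal B$ from potential fields to $V$, independent of $\epsilon$, such that*

$$
\mathfrak d\mathcal BX=\mathfrak dX,\qquad \|\mathcal BX\|\lesssim\|X\|,\qquad\|\mathcal BX\|_{H^1}\lesssim\|\nabla X\|. \tag{3.7}
$$

**Proof.** The field $X_h$ has zero horizontal mean, and $X_3$ vanishes at $y=1$. So the first inequality and the bound for $a^{1/2}X/y$ follow from the inequalities of Poincaré and Hardy. The $L^\infty_yL^2_h$ bound then follows by integrating $\partial_y(y^\alpha|X|^2)$.

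Put $\phi=y^{\alpha+1}X_3\in H^1_0$. Since $\nabla_hX_3=\partial_yX_h$, we have $\int\nabla_hX_3\cdot\nabla_h\phi=\int\operatorname{div}_hX_h\,\partial_y\phi$. Substituting $\operatorname{div}_hX_h=\mathfrak dX-\partial_yX_3-\alpha X_3/y$ and integrating by parts gives
$$
\int y^{\alpha+1}|\nabla X_3|^2+\frac\alpha2\int y^{\alpha-1}X_3^2=\int\mathfrak dX\,\partial_y\phi .
$$
This controls $\nabla X_3$ and $X_3/y$. It therefore controls $\partial_yX_h$ and $\operatorname{div}_hX_h$, and so also $\nabla_hX_h$. This proves (3.6).

Let $X=\nabla\psi$. Choose $\chi_0\in C_c^\infty(-\frac12,\frac12)$ with $\chi_0(0)=0$ and $\chi_0'(0)=1$. Define $\Phi$ by its nonzero horizontal Fourier modes,
$$\hat\Phi(\varpi,y)=|\varpi|^{-1}\chi_0(|\varpi|(y-1))\,\hat\psi(\varpi,1),\qquad \varpi\in\mathbb Z^2\setminus\{0\},$$
and put $\mathcal BX=X-\bar\rho^{-1}(\nabla_h\partial_y\Phi,-\Delta_h\Phi)$. The subtracted field is anelastic, is supported in $\{y\ge\frac12\}$, and equals $X$ at $y=1$. Plancherel's identity and the trace theorem for $\psi$ give (3.7). ∎

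## 4. Uniform estimates for "ill-prepared" initial data

Throughout this section we consider a solution on $[0,T]$ such that

$$
\mathcal H+\mathcal L+\mathcal P\le\kappa^2,\qquad\mathcal I\le\kappa^2, \tag{4.1}
$$

with $\kappa$ small. By definition,

$$
|\nabla\xi|_n\le\kappa,\qquad \langle v\rangle_n+\langle W\rangle_n\le g,\qquad B_n+a|\nabla\xi|_n\lesssim\Lambda g,\qquad a^{1/2}|\nabla\xi|_n\le\tau^{1/2}g. \tag{4.2}
$$

We also have $E_j\lesssim\tau D_j$, $\mathcal E\lesssim\tau\mathcal D$ and $y^{\alpha+1}\lesssim\epsilon\Lambda$. Since $\|\tau g\|_*\le\kappa$, every function $F(t)\ge0$ satisfies

$$
\int_0^T\tau g^2F\,dt\lesssim\kappa^2\Big(\sup_{[0,T]}F+\int_0^T\frac F\tau\,dt\Big). \tag{4.3}
$$

The energy identities below are justified, for fixed $\epsilon$, by the Lions–Magenes lemma for (2.6) and by Friedrichs' commutator lemma for transport equations. The field $w$ is Lipschitz and tangent to $\partial\Omega$.

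### 4.1. The nonlinear terms

**Lemma 4.1.** *At every time,*

$$
\|\bar\rho^{1/2}\langle v\rangle_n\|+\|\bar\rho^{1/2}\langle w\rangle_n\|\lesssim\kappa, \tag{4.4}
$$

$$
\sup_\Omega\Lambda^{-1}B_{n-1}+\|\langle\nabla v\rangle_{n-1}\|+\|\langle\nabla w\rangle_{n-1}\|\lesssim\kappa(\epsilon\tau)^{-1/2}, \tag{4.5}
$$

$$
\epsilon|v|_r+\epsilon|w|_r+[\bar\rho w_3]_r\lesssim\kappa. \tag{4.6}
$$

**Proof.** The bound (4.4) follows from (2.7) and $\langle w\cdot\nabla\xi\rangle_n\lesssim\kappa\langle w\rangle_n$.

For (4.5), integrate $\partial_t|F|^2=2\epsilon^{-1}F\cdot Z_0F$ over subintervals of $[(t-1)_+,t]$. On this interval the weights are comparable to their values at time $t$, and $\int g^2\,dt\lesssim\kappa^2/\tau$. When $t\le1$ we also use $\epsilon g(0)^2\le\kappa^2$.

In $|v|_r$, the terms with no factor $N$, or with at least two, are bounded by $\Lambda^{-1}B_{n-1}$. For $|I|\le r-1$, the estimate (4.5) and $\Lambda\lesssim\tau^{1/2}/\epsilon$ give
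$$
|Z^INv|^2\le2\int_0^1|Z^INv|\,|Z^I(1+N)\partial_yv|\,dy\lesssim\|\langle\nabla v\rangle_{n-1}\|\sup_\Omega B_{n-1}\lesssim\kappa^2\epsilon^{-2}.
$$
The same argument applies to $w$.

Finally, $\langle\bar\rho w_3\rangle_r\lesssim\kappa$ by (3.4) and (4.4). Since $N(\bar\rho w_3)=-y^{\alpha+1}\operatorname{div}_hw_h$, the other terms of $[\bar\rho w_3]_r$ are $\lesssim\Lambda^{-1}y^{\alpha+1}|w|_r\lesssim\kappa$. ∎

We abbreviate
$$
\mathsf d_j=\|\langle\nabla v\rangle_j\|^2,\qquad \mathsf p_j=\|a^{1/2}\langle\nabla\xi\rangle_j\|^2,\qquad \mathsf x_j=\|\langle\nabla\xi\rangle_j\|^2,\qquad \mathfrak g_j=\tau^{1/2}gE_j^{1/2}.
$$
Thus $E_j=\|\bar\rho^{1/2}\langle v\rangle_j\|^2+\mathsf p_j+\mathsf x_j/\tau$ and $D_j=\mathsf d_j+\mathsf p_j/\tau+\mathsf x_j/\tau^2$.

**Lemma 4.2.** *For $j\le k$,*

$$
\|\langle w\rangle_j\|+\|\langle\nabla w\rangle_j\|+\|\langle\xi_t\rangle_j\|\lesssim\mathsf d_j^{1/2}+\mathfrak g_j, \tag{4.7}
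$$

$$
\|\langle\tilde G\rangle_j\|\lesssim\kappa\,\mathsf d_j^{1/2}+\mathfrak g_j. \tag{4.8}
$$

**Proof.** In each product one factor has order at most $k/2=n-5$. Hence (4.2) gives
$$
\langle\nabla w\,\nabla\xi\rangle_j\lesssim\kappa\langle\nabla w\rangle_j+\Lambda g\langle\nabla\xi\rangle_j,\qquad
\langle w\cdot\nabla\xi\rangle_j\lesssim\kappa\langle w\rangle_j+g\langle\nabla\xi\rangle_j,
$$
$$
\langle G\rangle_j\lesssim\kappa\langle\nabla v\rangle_j+\Lambda g\langle\nabla\xi\rangle_j .
$$
Also $g\|\Lambda\langle\nabla\xi\rangle_j\|\le\mathfrak g_j$. Now (4.7) follows from (2.7), (3.3) and $\xi_t=v-w-w\cdot\nabla\xi$.

In $\bar\rho v\otimes w$, put the lower-order factor, together with $\bar\rho$, in $L^2_yL^\infty_h$, where it is $O(\kappa)$ by (4.4). Put the other factor in $L^\infty_yL^2_h$. This gives (4.8). ∎

### 4.2. Tangential estimates

Let $\mathcal D_m=D_m$ and $\mathcal D_k=\mathcal D$. For $j\in\{m,k\}$ put $\mathfrak r_j=\kappa\mathcal D_j+\kappa^{-1}\mathfrak g_j^2$. By (4.3),

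$$
\int_0^T(\mathfrak r_k+\tau^\beta\mathfrak r_m)\,dt\lesssim\kappa^3. \tag{4.9}
$$

**Lemma 4.3.** *For $j\in\{m,k\}$ there are functionals $e_j\sim\|\bar\rho^{1/2}\langle v\rangle_j\|^2+\mathsf p_j$ and $z_j$, with $|z_j|\lesssim\min(e_j,\mathsf d_j)^{1/2}\mathsf x_j^{1/2}$, such that*

$$
e_j'+c\,\mathsf d_j\lesssim\mathfrak r_j, \tag{4.10}
$$

$$
z_j'+c\,\mathsf p_j\lesssim\mathsf d_j+\mathfrak r_j+(\mathsf d_j+\mathfrak r_j)^{1/2}\mathsf x_j^{1/2}. \tag{4.11}
$$

**Proof.** Let $|I|\le j$, and put $X=Z^I\xi$, $U=Z^Iv$ and $s=\mathfrak dX$. Then $s_t=\mathfrak dU-\mathfrak dZ^I(w\cdot\nabla\xi)$. For any anelastic $w$ and any $X$,

$$
\begin{aligned}
\mathfrak d(w\cdot\nabla X)&=\partial_iw_l\,\partial_lX_i+W\cdot(\nabla_h,N)\operatorname{div}X+\alpha W_3\partial_yX_3+\alpha w_h\cdot\nabla_hX_3/y\\
&=w\cdot\nabla\mathfrak dX+\partial_iw_l\,\partial_lX_i+\alpha W_3X_3/y .
\end{aligned}\tag{4.12}
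$$

*Step 1. The commutators.* We say that $R$ is a *remainder* if
$$\|a^{1/2}R\|\lesssim\tau^{1/2}g\,(\mathcal D_j^{1/2}+\mathfrak g_j).$$
In that case $|\int asR|\lesssim\mathfrak g_j(\mathcal D_j^{1/2}+\mathfrak g_j)\lesssim\mathfrak r_j$.

Consider $\mathfrak d(w'\cdot\nabla\xi'')$, where $w'=Z^{I'}w$, $\xi''=Z^{I''}\xi$, $I'+I''=I$ and $I'\ne0$. We use the first line of (4.12).

Suppose first that $|I''|\le n-3$. The first three terms have weighted norm $\lesssim\|w'\|_{H^1}\sup a^{1/2}|\nabla\xi|_n$. In the last term, put $w'$ in $L^\infty_yL^2_h$ and $a^{1/2}\nabla_h\xi''/y$ in $L^2_yL^\infty_h$, and use (3.6). By (4.2) and (4.7), all four terms are remainders.

Otherwise $j=k$ and $|I'|\le n-8$. By (3.4), $W'=Z^{I'}W$ and all entries of $\nabla w'$ except $\partial_yw_h'$ are $O(g)$ pointwise. The exceptional entries occur only in $\partial_yw'_h\cdot\nabla_h\xi''_3$. There we use
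$$\|\partial_yw'\|_{L^2_yL^\infty_h}\lesssim g,\qquad \|a^{1/2}\nabla_h\xi''\|_{L^\infty_yL^2_h}\lesssim\mathsf p_k^{1/2}.$$
The total is $\lesssim g\|a^{1/2}|\nabla\xi|_k\|\le\tau^{1/2}g\,\mathcal D^{1/2}$, again a remainder.

For $I'=0$ we use the second line of (4.12) in the same way. We arrive at
$$
D_ts=\mathfrak dU-\partial_yw_h\cdot\nabla_hX_3+R,
$$
where $R$ is a remainder.

*Step 2. The corrected test function.* Put
$$
\chi=1-\Lambda^{-2},\qquad Y=(\chi X_3\,\partial_yw_h,\,0)\in V .
$$
Then
$$\mathfrak dY-\partial_yw_h\cdot\nabla_hX_3=-\Lambda^{-2}\partial_yw_h\cdot\nabla_hX_3+\chi X_3\,\partial_y\operatorname{div}_hw_h .$$
The first term on the right is a remainder because $|\partial_yw|\le\Lambda g$. The second is a remainder by the mixed norms just used. Thus

$$
D_ts=\mathfrak d(U-Y)+R, \tag{4.13}
$$

with a new remainder $R$.

We need three bounds on $Y$. First, $|\nabla\chi|\lesssim\chi/y$, $|\nabla w|_1\le\Lambda g$ and $\chi\Lambda\le(a\tau)^{1/2}$. So (3.6) gives
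$$\|\nabla Y\|\lesssim g\tau^{1/2}\big(\|a^{1/2}\nabla X\|+\|a^{1/2}X/y\|\big)\lesssim\mathfrak g_j.$$
Second, by (3.6) and (4.5),
$$
\Big|\int\bar\rho U\cdot Y\Big|\le\|\bar\rho^{1/2}U\|\,\|\bar\rho^{1/2}X\|_{L^\infty_yL^2_h}\|\partial_yw\|_{L^2_yL^\infty_h}\lesssim\kappa\|\bar\rho^{1/2}U\|\,\|a^{1/2}\nabla X\| .
$$
Third, we have $|\chi_t|\le1$, $\bar\rho/\epsilon\lesssim a^{1/2}/y$ and $|X_t|\lesssim\langle v\rangle_j+\langle w\rangle_j+g\langle\nabla\xi\rangle_j$. Therefore
$$
\bar\rho|Y_t|\lesssim\frac{a^{1/2}|X|}{y}\langle\partial_yw\rangle_1+\bar\rho|\partial_yw|\big(\langle v\rangle_j+\langle w\rangle_j\big)+\bar\rho g^2\Lambda\langle\nabla\xi\rangle_j .
$$
Multiply by $|U|$ and integrate. In the first two terms put $\partial_yw$ and its derivatives in $L^2_yL^\infty_h$. Put $U$ in $L^\infty_yL^2_h$ in the first term, and $\langle v\rangle_j+\langle w\rangle_j$ in that space in the second. This gives
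$$
\int\bar\rho|U||Y_t|\lesssim gE_j^{1/2}(\mathsf d_j^{1/2}+\mathfrak g_j)+\tau^{1/2}g^2E_j\lesssim\mathfrak r_j .
$$

*Step 3. The two inequalities.* Apply $Z^I$ to (2.6) and take $\varphi=U-Y$. By (4.13) and $\operatorname{div}(aw)=aW_3$,
$$
\int as\,\mathfrak d(U-Y)=\frac12\frac d{dt}\int as^2-\frac12\int aW_3s^2-\int asR .
$$
Here $\int a|W_3|s^2\lesssim gE_j\lesssim\mathfrak g_jD_j^{1/2}$. Korn's inequality, (4.8) and Step 2 now give (4.10), with
$$
e_j=\sum_{|I|\le j}\int\Big(\tfrac12\bar\rho|U|^2+\tfrac12as^2-\bar\rho U\cdot Y\Big).
$$
Next take $\varphi=\mathcal BX$. This gives
$$
\frac d{dt}\int\bar\rho U\cdot\mathcal BX+\int as^2=\int\bar\rho U\cdot\mathcal BX_t-\int(\mathbb S(\nabla U)+Z^I\tilde G):\nabla\mathcal BX .
$$
Lemmas 3.2 and 4.2 yield (4.11), with $z_j=\sum_{|I|\le j}\int\bar\rho U\cdot\mathcal BX$. ∎

### 4.3. Normal derivatives and higher-order estimates

Put $q=\partial_y\xi_3$. All the other entries of $\nabla\xi$ are entries of $\nabla_h\xi$. Let $\mathbb A=\operatorname{diag}(\mu,\mu,\nu)$. From (2.5) and (2.2),

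$$
\Theta e_3=\mathbb A\partial_yv+aq\,e_3+\ell(\nabla_hv)+a\,\ell(\nabla_h\xi)+Ge_3, \tag{4.14}
$$

$$
D_t\nabla\xi=\nabla v-\nabla w-\nabla\xi\,\nabla w. \tag{4.15}
$$

For $j\in\{n,k\}$ define
$$
A_j=\langle\nabla v\rangle_j+\langle\nabla w\rangle_j+\Lambda(\langle v\rangle_j+\langle W\rangle_j)+a\langle\nabla\xi\rangle_j,\qquad
\mathcal R_j=\kappa(B_j+a|\nabla\xi|_j)+B_r|\nabla\xi|_j .
$$

**Lemma 4.4.** *For $j\in\{n,k\}$ there is $Q_j\sim[Nq]_{j-1}$ such that, pointwise,*

$$
|\nabla\xi|_j\sim\langle\nabla\xi\rangle_j+Q_j,\qquad B_j\lesssim A_j+aQ_j+\mathcal R_j,\qquad D_tQ_j+c\,aQ_j\lesssim A_j+\mathcal R_j. \tag{4.16}
$$

**Proof.** *Step 1. The nonlinear terms.* We claim that, for $|I|+l\le j$,

$$
|G|_j+|\nabla w\,\nabla\xi|_j+[y\bar\rho\,w\cdot\nabla v]_{j-1}+\Lambda^{-(l-1)_+}\big|(Z^IN^lD_t-D_tZ^IN^l)\nabla\xi\big|\lesssim\mathcal R_j. \tag{4.17}
$$

The first two terms are bounded by the product rule. The definitions and the formula for $NW_3$ in (3.4) give
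$$
|v|_j+|w|_j+\Lambda\big([v]_j+[w]_j+|W_3|_j\big)\lesssim B_j .
$$
Write $y\bar\rho\,w\cdot\nabla v=y^{\alpha+1}w_h\cdot\nabla_hv+(\bar\rho w_3)Nv$. By (4.6), the third term of (4.17) is
$$
\lesssim y^{\alpha+1}\big(|w|_r[v]_j+|v|_r[w]_j+|v|_r[W_3]_j\big)+[\bar\rho w_3]_r|v|_j\lesssim\kappa B_j .
$$
In the commutator with $W\cdot(\nabla_h,N)$, suppose that $j_1\ge1$ derivatives fall on $W$ and $j_2\le j-j_1$ on $(\nabla_h,N)\nabla\xi$. With its weight, such a term is
$$\lesssim(|w_h|_{j_1}+\Lambda|W_3|_{j_1})|\nabla\xi|_{j_2+1}\lesssim B_{j_1}|\nabla\xi|_{j_2+1}.$$
One of the two indices is at most $r$. This proves (4.17).

*Step 2. Induction on the number of factors $N$.* Let $|F|_{j,l}$ be the part of $|F|_j$ with at most $l$ such factors. For $1\le l\le j$ put
$$Q_{j,l}=\Lambda^{1-l}\sum_{|I|\le j-l}|Z^IN^lq|.$$
Multiply the momentum equation by $y$ and use (4.14):
$$
\mathbb AN\partial_yv+aNq\,e_3=\epsilon^{-1}y^{\alpha+1}Z_0v+y\bar\rho\,w\cdot\nabla v+\ell(y\nabla_h\nabla v)+a\,\ell(\nabla\xi,y\nabla_h\nabla\xi)+\ell(NG,y\nabla_hG).
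$$
Apply $\Lambda^{1-l}Z^IN^{l-1}$, with $|I|+l\le j$. Since $y^{\alpha+1}\lesssim\epsilon\Lambda$, the first term on the right contributes at most $C(\Lambda\langle v\rangle_j+|\nabla v|_{j,l-1})$. Hence

$$
\Lambda^{1-l}\big|Z^IN^l\mathbb A\partial_yv+a\,Z^IN^lq\,e_3\big|\lesssim\Lambda\langle v\rangle_j+|\nabla v|_{j,l-1}+a|\nabla\xi|_{j,l-1}+\mathcal R_j . \tag{4.18}
$$

The entries $\nabla_h\xi$, $\nabla_hv$ and $\nabla_hw$ are reduced to the previous level by $N\nabla_h=y\nabla_h\partial_y$. The entry $\partial_yw_3$ is reduced by (3.4), and $\partial_yw_h$ is given by (2.7). Induction on $l$ yields
$$
|\nabla\xi|_{j,l}\lesssim\langle\nabla\xi\rangle_j+\sum_{i\le l}Q_{j,i},\qquad
|\nabla v|_{j,l}+|\nabla w|_{j,l}\lesssim A_j+a\sum_{i\le l}Q_{j,i}+\mathcal R_j .
$$

Now apply $Z^IN^l$ to the equation for $q$ in (4.15), and eliminate $Z^IN^l\partial_yv_3$ by (4.18). The term $Z^IN^l\partial_yw_3$ belongs to level $l-1$. Also $D_t\Lambda^{1-l}\le C|W_3|\Lambda^{1-l}$. We obtain
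$$
D_tQ_{j,l}+\frac a\nu Q_{j,l}\lesssim A_j+a\sum_{i<l}Q_{j,i}+\mathcal R_j .
$$
Take $Q_j=\sum_lK^{-l}Q_{j,l}$, with $K$ a large fixed constant. ∎

**Lemma 4.5** (Higher-order energy). $\mathcal H\lesssim\mathcal I+\kappa^3$.

**Proof.** By (4.9) and (4.10),
$$\sup_{[0,T]}e_k+\int_0^T\mathsf d_k\,dt\lesssim\mathcal I+\kappa^3.$$

Suppose that $F\ge0$ and $D_tF+c_0aF\le H$, with $c_0\ge0$. Multiply by $F/\tau$ and use $|\operatorname{div}w|\lesssim g$ and Young's inequality. This gives

$$
\frac d{dt}\frac{\|F\|^2}{\tau}+\frac{\|F\|^2}{2\tau^2}+\frac{2c_0}{\tau}\|a^{1/2}F\|^2\le\frac2\tau\int HF+Cg^2\|F\|^2. \tag{4.19}
$$

First take $F=\langle\nabla\xi\rangle_k$ and $c_0=0$. By (4.15), (4.2) and (4.7), we may take $\|H\|^2\lesssim\mathsf d_k+\tau g^2\mathcal E$. Then (4.3) gives
$$\sup_{[0,T]}\frac{\mathsf x_k}{\tau}+\int_0^T\frac{\mathsf x_k}{\tau^2}\,dt\lesssim\mathcal I+\kappa^3.$$
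Dividing (4.11) by $\tau$ and integrating now gives the same bound for $\int_0^T\mathsf p_k/\tau\,dt$. Thus $\sup E_k+\int_0^TD_k\,dt\lesssim\mathcal I+\kappa^3$.

For small $\kappa$, (4.16) and (4.2) imply $\mathcal R_k\lesssim\kappa(A_k+aQ_k)+\Lambda g|\nabla\xi|_k$. Hence
$$
D_tQ_k+c\,aQ_k\lesssim H,\qquad B_k\lesssim H+aQ_k,\qquad\text{where } H=A_k+\Lambda g|\nabla\xi|_k .
$$
Since $a/\Lambda\le\Lambda/\tau$, the bound (4.7) gives $\|\Lambda^{-1}H\|^2\lesssim D_k+\tau g^2\mathcal E$. Apply (4.19) with $F=Q_k$, using
$$\tau^{-1}\int HQ_k\le\|\Lambda^{-1}H\|\,\|\tau^{-1}\Lambda Q_k\|.$$
This bounds $\sup\tau^{-1}\|Q_k\|^2$ and $\int_0^T\tau^{-2}\|\Lambda Q_k\|^2dt$ by $C(\mathcal I+\kappa^3)$. The same bound for $\int_0^T\|\Lambda^{-1}B_k\|^2dt$ follows. ∎

### 4.4. Decay and pointwise estimates

**Lemma 4.6** (Decay). *For every $\theta>0$, we have $\mathcal L\le C(\theta)(\mathcal I+\kappa^3)+\theta\mathcal P$.*

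**Proof.** We drop the index $m$. Multiply (4.10) by $\tau^\beta$ and (4.11) by $C_1\tau^{\beta-1}$, and add. Since $e\lesssim\mathsf d+\mathsf p$, a large fixed $C_1$ absorbs the term $\beta\tau^{\beta-1}\mathsf p$. Young's inequality gives
$$
(\tau^\beta e+C_1\tau^{\beta-1}z)'+c(\tau^\beta\mathsf d+\tau^{\beta-1}\mathsf p)\lesssim\tau^\beta\mathfrak r+\mathsf d+\tau^{\beta-2}\mathsf x .
$$
Also $C_1\tau^{\beta-1}|z|\le\frac12\tau^\beta e+C\tau^{\beta-2}\mathsf x$. By (4.9) and Lemma 4.5,
$$
\mathcal L\lesssim\mathcal I+\kappa^3+\sup_{[0,T]}\tau^{\beta-1}\mathsf x+\int_0^T\tau^{\beta-2}\mathsf x\,dt .
$$

The set $\{a\tau\le K\}$ has measure $\lesssim(K/\tau)^{1/(\alpha+1)}$. Splitting $\Omega$ accordingly,
$$
\mathsf x\le K^{-1}\tau\,\mathsf p+C(K/\tau)^{1/(\alpha+1)}\mathcal P .
$$
Put $\sigma=1+\frac1{\alpha+1}-\beta=2-\frac1\gamma-\beta>0$. The times $t\ge t_0\ge1$ contribute at most $CK^{-1}\mathcal L+CK^{1/(\alpha+1)}t_0^{-\sigma}\mathcal P$. The times $t\le t_0$ contribute at most $Ct_0^\beta\mathcal H$. Choose first $K$, then $t_0$, large. ∎

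**Lemma 4.7** (Pointwise bounds). $\mathcal P\lesssim\mathcal I+\mathcal H+\mathcal L$.

**Proof.** Put $f^2=D_{n+3}+\mathfrak g_{n+3}^2$. On unit time intervals apply (3.2), with $j=n+3$ and $R^{2(k-m)}\sim\tau^\beta$, to $\bar\rho^{1/2}v$, $\nabla v$, $\nabla\xi$ and $a^{1/2}\nabla\xi$. This gives
$$\sup_{[0,T]}\tau^{\beta'}E_{n+3}+\int_0^T\tau^{\beta'}D_{n+3}\,dt\lesssim\mathcal H+\mathcal L.$$
(For $t\le1$ the bound is immediate.) By (4.3) and $\beta'>1$,

$$
\Big(\int_0^Tf\,dt\Big)^2+\int_0^T\tau f^2\,dt\lesssim\mathcal H+\mathcal L. \tag{4.20}
$$

By (3.1), (3.5), (3.6) and Lemma 4.2,
$$
\langle v\rangle_{n+1}+\langle w\rangle_{n+1}+\langle W_3\rangle_n+\langle\partial_yw_3\rangle_n\lesssim f,\qquad a\langle\nabla_h\xi\rangle_n\lesssim a^{1/2}\mathsf p_{n+3}^{1/2}\le\Lambda f .
$$
Integrate the momentum equation downward from the vacuum boundary:

$$
\Theta e_3=y^{\alpha+1}W_3v+\int_0^y\Big(\epsilon^{-1}\bar\rho Z_0v-\operatorname{div}_h\big(\mathbb S(\nabla v)+\tilde G+\Theta_1\big)\Big)dy'. \tag{4.21}
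$$

In $\langle\cdot\rangle_n$, the first term is $\lesssim y^{\alpha+1}\epsilon^{-1/2}f$ by (4.5). The inertial term is $\lesssim\epsilon^{-1}y^{\alpha+1}f$. The stress terms are $\lesssim f+a^{1/2}\mathsf p_{n+3}^{1/2}$ by (4.8). Thus $\langle\Theta e_3\rangle_n\lesssim\Lambda f$, and (4.14) gives
$$
\langle\mathbb A\partial_yv+aq\,e_3\rangle_n\lesssim\Lambda f+\mathcal R_n .
$$

Together with (2.7), this gives $A_n\lesssim\Lambda f+a\langle q\rangle_n+\mathcal R_n$. Together with (4.15) and (4.17), it gives
$$
(D_t+a/\nu)\big(\langle q\rangle_n+\langle\nabla_h\xi\rangle_n\big)\lesssim\Lambda f+\mathcal R_n .
$$
Let $Q=\langle q\rangle_n+\langle\nabla_h\xi\rangle_n+c_1Q_n$, with $c_1>0$ small and fixed. Then $Q\sim|\nabla\xi|_n$. Since $\mathcal R_n\lesssim\kappa(B_n+aQ)$, this term can be absorbed, and (4.16) yields

$$
B_n\lesssim\Lambda f+aQ,\qquad D_tQ+c\,aQ\lesssim\Lambda f. \tag{4.22}
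$$

Along a trajectory of $w$ we have $|D_t\log a|=(\alpha+1)|W_3|\lesssim f$. By (4.20), $a$ changes along it only by a bounded factor. Freezing $a$ at the endpoint, we get
$$
Q(t)\lesssim e^{-cat}Q(0)+\int_0^te^{-ca(t-t')}\Lambda(t')f(t')\,dt' .
$$
Write $\tau'=1+t'$. The bound $\Lambda(t')\le1+(a\tau')^{1/2}$, the Cauchy–Schwarz inequality and (4.20) give $Q^2\lesssim\mathcal I+\mathcal H+\mathcal L$. Moreover,
$$
\Lambda(t)e^{-cat}\lesssim\Lambda(0),\qquad \Lambda(t)\Lambda(t')e^{-ca(t-t')}\lesssim1+(\tau\tau')^{1/2}a\,e^{-ca(t-t')} .
$$
With $\mathcal M$ the Hardy–Littlewood maximal operator in time, it follows that
$$
\sup_\Omega\Lambda Q\lesssim\mathcal I^{1/2}+\int_0^Tf\,dt+\tau^{1/2}\mathcal M(\tau^{1/2}f).
$$
By (4.22) and (4.7), $\tau g\lesssim\tau f+\sup_\Omega\Lambda Q$. The $L^2$ bound for $\mathcal M$ and (4.20) complete the proof. ∎

**Proof of Theorem 2.2.** Lemmas 4.5–4.7, with $\theta$ small, show that (4.1) implies
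$$\mathcal H+\mathcal L+\mathcal P\le C_2(\mathcal I+\kappa^3).$$
Take $\kappa^2=C_3\mathcal I$ with $C_3$ large, and then take $\mathcal I_0$ small. Then (4.1) holds for small $T$, and its first inequality improves by a factor of two. Theorem 2.1 and continuity in $T$ give a global solution satisfying (2.8), hence (2.9).

It remains to prove (2.10). By (3.1) and (3.6), $a^{1/2}|\nabla_h\xi|\lesssim\mathsf p_3^{1/2}\lesssim\kappa$. Estimate (4.21) without derivatives, using now $|\bar\rho w_3|\lesssim\kappa$, $\|\bar\rho^{1/2}\langle v\rangle_3\|\lesssim\kappa$ and $\mathsf p_3\lesssim\kappa^2$. We get
$$
|\mathbb A\partial_yv+aq\,e_3|\lesssim f+\kappa a^{1/2}+\kappa(|\nabla v|+a|q|).
$$
As above, (2.7) and (4.15) then give $D_t|q|+c\,a|q|\lesssim f+\kappa a^{1/2}$. Integration along trajectories gives $a^{1/2}|q|\lesssim\kappa$. This proves the first bound in (2.10).

The free surface is the image of $\{y=0\}$, and $\xi_3|_{y=0}=-\int_0^1q\,dy$. The second bound follows by evaluating $\int_0^1(1+a)^{-1/2}dy$. ∎

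## 5. Singular limit

In this section $\kappa^2=C\mathcal I_0$, and we usually omit the superscript $\epsilon$.

**Proof of Theorem 2.4.** By (2.10), uniformly in time, $\xi\to0$ in $L^\infty$ and $\nabla\xi\to0$ in $L^p$ for every $p<\infty$. Also $\bar\rho|J-1|\to0$ uniformly. Hence $\rho^\epsilon\to\bar\rho$ uniformly.

The fields $v$ and $w$ are bounded in $L^2(0,\infty;H^1)$, and $v-w=\xi_t+w\cdot\nabla\xi\to0$ in distributions. Along a subsequence they have a common weak limit $u\in L^2(0,\infty;V_0)$. The convergence of $\rho^\epsilon u^\epsilon$ follows by the change of variables $\eta$.

Fix $\varphi\in V_0$ and put $\Phi=\varphi\cdot\nabla\eta=\varphi+\varphi\cdot\nabla\xi$. We have
$$|\nabla(\varphi\cdot\nabla\xi)|\lesssim(|\nabla\varphi|+|\varphi_h|+|\varphi_3|/y)\,|\nabla\xi|_1.$$
The factor $|\nabla\xi|_1\le\min(\kappa,\tau g/\Lambda)$ is bounded and tends to zero in measure on $[0,T]\times\Omega$. So $\Phi\in V$, and $\Phi\to\varphi$ in $L^2(0,T;H^1)$.

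Test the momentum equation with $\Phi$. By (2.4), pressure and gravity contribute $\epsilon^{-2}\int\bar\rho\,\varphi\cdot\nabla\vartheta=0$. Furthermore,
$$D_t\Phi=\varphi\cdot\nabla v+(w\cdot\nabla\varphi-\varphi\cdot\nabla w)\cdot\nabla\eta,\qquad \int\bar\rho v\cdot(\varphi\cdot\nabla v)=0.$$
We obtain a form of Kelvin's circulation theorem:

$$
\frac d{dt}\int\bar\rho v\cdot\Phi=\int\bar\rho v\cdot\big((w\cdot\nabla\varphi-\varphi\cdot\nabla w)\cdot\nabla\eta\big)-\int\Sigma:\nabla\Phi. \tag{5.1}
$$

This identity contains no singular term and no product of $v$ with itself.

By (3.1) and (4.4), the right side of (5.1) is bounded in $L^1(0,T)$. It is also equi-integrable, since it is bounded by $C(\|v\|_{H^1}+\|w\|_{H^1})\|\varphi\|_{H^1}$. So $\int\bar\rho v\cdot\Phi$ is precompact in $C[0,T]$. By (2.7), it differs from $\int\bar\rho w\cdot\varphi$ by $o(1)$ in $L^2(0,T)$.

Rellich's theorem and the last assertion of Lemma 3.1 imply the following. For each $\theta>0$ there are finitely many $\varphi_i\in V_0$ such that every anelastic $F$ satisfies
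$$
\|F\|_{L^3}\le\theta\|F\|_{H^1}+C(\theta)\sum_i\Big|\int\bar\rho F\cdot\varphi_i\Big| .
$$
Hence $w\to u$ in $L^2(0,T;L^3)$. The decay in (2.8), with (4.7), extends this to $T=\infty$.

We now pass to the limit in the time integral of (5.1). The factor $\nabla\eta$ may be replaced by $I$, because $\nabla\xi\to0$ in $L^\infty_tL^6$. Then
$$\int\bar\rho v\cdot(w\cdot\nabla\varphi)\to\int\bar\rho u\cdot(u\cdot\nabla\varphi),$$
$$-\int\bar\rho v\cdot(\varphi\cdot\nabla w)=\int\bar\rho(\varphi\cdot\nabla v)\cdot w\to\int\bar\rho(\varphi\cdot\nabla u)\cdot u=0,$$
both after integration in time. Also $\Sigma\rightharpoonup\mathbb S(\nabla u)$ in $L^2$. This proves (2.11).

By (4.4), $\|\bar\rho^{1/2}u\|_{L^2_yL^\infty_h}\lesssim\kappa$. For two solutions $u,\tilde u$ with such a bound, (3.1) gives
$$\|\bar\rho(u\otimes u-\tilde u\otimes\tilde u)\|\lesssim\kappa\|u-\tilde u\|_{H^1}.$$
The energy estimate for their difference gives $u=\tilde u$. Hence the whole family converges. The same bound gives $\bar\rho u\otimes u\in L^2_tL^2$, so $u$ satisfies the energy equality.

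Finally, let the data be well-prepared, and put $A^\epsilon=J^{1/2}\nabla v(\nabla\eta)^{-1}$. Then $A^\epsilon\rightharpoonup\nabla u$. The potential energy relative to the steady state is
$$\int\frac a\gamma\big(\alpha(J^{-1/\alpha}-1)+\operatorname{div}\xi\big)=O(\|a^{1/2}\nabla\xi\|^2).$$
The energy identity for (1.1) and the decay (2.9) therefore give
$$
\int_0^\infty\!\!\int\mathbb S(A^\epsilon):A^\epsilon\,dt\to\frac12\int\bar\rho|u_0|^2=\int_0^\infty\!\!\int\mathbb S(\nabla u):\nabla u\,dt .
$$
So the symmetric part of $A^\epsilon$ converges strongly. Since
$$|A^\epsilon-\nabla v|\lesssim\kappa|\nabla(v-u)|+|\nabla\xi||\nabla u|,$$
Korn's inequality gives $v\to u$ in $L^2(0,\infty;H^1)$. ∎

**Proof of Theorem 2.5.** *Step 1. The equation.* Put $y=\delta z$, so that $a=z^{\alpha+1}/\alpha$, and let $\mathcal J^\epsilon=1+q$. Fix $T$ and $z_0$. On $\{t\le T,\ z\le z_0\}$ the weight $\Lambda$ is bounded, so $|\nabla v|+|\nabla w|\lesssim g$ there. In this step, constants may depend on $T$ and $z_0$, and $o(1)$ is meant in $L^2_tL^\infty$ on this set.

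From $|\nabla\xi|_n\le\kappa$ and $\mathsf p_3\lesssim\kappa^2$ we get $\sup_t\mathsf x_3\to0$. By (3.1), $\nabla_h\xi\to0$ uniformly. Thus $\nabla\eta-\operatorname{diag}(1,1,\mathcal J^\epsilon)\to0$ and $J-\mathcal J^\epsilon\to0$ uniformly. By (4.21),
$$|\Theta e_3|\lesssim\epsilon^{-1}y^{\alpha+1}f+y^{1/2}(f+a^{1/2})=o(1).$$
In view of (2.3), the third component of this relation is
$$
\nu\,\frac{\partial_yv_3}{\mathcal J^\epsilon}+\lambda\operatorname{div}_hv_h+\frac{z^{\alpha+1}}{\alpha+1}\big(1-(\mathcal J^\epsilon)^{-\gamma}\big)=o(1).
$$
By (4.15),
$$D_t\log\mathcal J^\epsilon=\frac{\partial_yv_3}{\mathcal J^\epsilon}-\partial_yw_3+o(1).$$

The functions $w_h$, $\operatorname{div}_hv_h$ and $\operatorname{div}_hw_h$ differ from their traces on $\{y=0\}$ by $O(\delta^{1/2}f)$. By (3.4), both $W_3$ and $\partial_yw_3$ equal $-\operatorname{div}_hw_h|_{y=0}/(\alpha+1)+o(1)$. The traces of $v_h$ and $w_h$ converge weakly to $b$ in $L^2(0,T;H^k(\mathbb T^2))$.

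The derivatives of $\mathcal J^\epsilon$ with respect to $\nabla_h$ and $z\partial_z$ are bounded up to order two, and $\partial_t\mathcal J^\epsilon$ is bounded in $L^2_tL^\infty$. So $\mathcal J^\epsilon$ is precompact in $C([0,T];C^1_{\rm loc}(z>0))$. Every limit solves (2.12). That equation has a unique solution, by integration along characteristics.

*Step 2. The surface.* By (2.10), $|\mathcal J^\epsilon-1|\lesssim(1+z^{\alpha+1})^{-1/2}$. This is integrable in $z$ because $\gamma<2$ means $\alpha>1$. Hence
$$\delta^{-1}\xi_3|_{y=0}=\int_0^{1/\delta}(1-\mathcal J^\epsilon)\,dz\to\zeta$$
locally uniformly. Since $\xi_h\to0$ uniformly, $\delta^{-1}\zeta^\epsilon$ has the same limit.

If $c_*d\equiv0$, then $\mathcal J\equiv1$ and $\zeta\equiv0$. For the converse, put $\phi=\mathcal J^\gamma-1$. It solves
$$
\Big(\partial_t+b\cdot\nabla_h-\frac d{\alpha+1}z\partial_z\Big)\phi=\gamma c_*d\,(1+\phi)-\frac{\gamma z^{\alpha+1}}{(\alpha+1)\nu}\,\phi .
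$$
Along a trajectory of $b$, let $F(t)=\int_0^\infty\phi^2dz$. Since $\int_0^\infty\phi\,dz=-\gamma\zeta+O(F)$, we get $F'\lesssim|d|(F+|\zeta|)$, with $F(0)=0$. So $\zeta\equiv0$ forces $\phi\equiv0$, and then $c_*d\equiv0$.

*Step 3. An example.* We have $c_*\ne0$ exactly when $\lambda\ne2\mu(\gamma-1)$. It remains to find data with $d\not\equiv0$.

Consider the functional $L(\varphi)=\int_{\mathbb T^2}\varphi_1(x',0)\sin x_1\,dx'$ on $V_0$. It is nonzero on the field $\bar\rho^{-1}(\partial_y,0,-\partial_1)\big(y^{\alpha+1}(1-y)^2\sin x_1\big)$. So $L(\varphi)=\int\mathbb S(\nabla\varphi):\nabla\varphi_0$ for some nonzero $\varphi_0\in V_0$. By Lemma 3.1 there is an anelastic $v_*\in C_c^\infty(\Omega)$ with $\int\bar\rho v_*\cdot\varphi_0\neq0$.

Take $\xi_0=0$ and $v_0=\theta v_*$, as Proposition 2.3 allows. Then $\int_0^\infty\|u\|_{H^1}^2dt=O(\theta^2)$. Integrating (2.11) in time with $\varphi=\varphi_0$ gives
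$$
\int_0^\infty\!\!\int_{\mathbb T^2}d\cos x_1\,dx'dt=\int_0^\infty L(u)\,dt=\theta\int\bar\rho v_*\cdot\varphi_0+O(\theta^2).
$$
The right side is nonzero for small $\theta\ne0$. ∎

## 6. Local existence

**Proof of Theorem 2.1.** Fix $\epsilon$, and put $T_0=0$ in case (i). On $\mathcal T=[T_0,T_0+T']$ define
$$
\begin{aligned}
|\!|\!|F|\!|\!|&=\|\langle F\rangle_k\|_{L^2_tL^2}+\|\Lambda^{-1}|F|_k\|_{L^2_tL^2}+\|\Lambda^{-1}|F|_n\|_{L^2_tL^\infty},\\
\|v\|_{\mathcal X}&=|\!|\!|\nabla v|\!|\!|+\|\langle v\rangle_k\|_{L^2_tL^2}+\|\bar\rho^{1/2}\langle v\rangle_k\|_{L^\infty_tL^2}.
\end{aligned}
$$
Let $\mathcal K$ be the set of pairs $(v,w)$ such that $v\in V$, $w$ is anelastic, $\|v\|_{\mathcal X}+\|w\|_{\mathcal X}\le R$, and the time derivatives of order less than $k$ at $T_0$ are those of the datum or of the given solution. For large $R$ this set is nonempty. In case (i) it contains the polynomials from the definition of admissibility. In case (ii) it contains a higher-order reflection of the solution across $T_0$.

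Below, $C_0$ may depend on $\epsilon$ and on the datum or given solution, but not on $R$ or $T'$. The symbol $o(1)$ denotes a quantity that tends to zero with $T'$, uniformly on $\mathcal K$. As before, $C$ is independent of $\epsilon$. We use the following fact repeatedly. A quantity with one derivative fewer than those in $\|\cdot\|_{\mathcal X}$ is bounded on $\mathcal T$ by its value at $T_0$ plus $o(1)$, so its $L^2(\mathcal T)$ norm is $o(1)$.

*Step 1. The displacement.* Given $(v,w)\in\mathcal K$, solve $\xi_t+w\cdot\nabla\xi=v-w$ with the prescribed value at $T_0$. Apply $Z^IN^l$ to (4.15). As in (4.17), the commutators are sums of terms bounded by $B_{j_1}|\nabla\xi|_{j_2}$, with one index at most $r$. Gronwall's inequality, in $L^\infty$ at order $n$ and in $L^2$ at order $k$, gives
$$
\sup_{\mathcal T\times\Omega}|\nabla\xi|_n\le C\kappa_0+o(1),\qquad \sup_{\mathcal T}\||\nabla\xi|_k\|\le C_0+o(1).
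$$
Put $\tilde\xi=\xi-P\xi$, which is a gradient. By Lemma 3.1, $\sup|\nabla\tilde\xi|_n$ and $\sup\||\nabla\tilde\xi|_k\|$ are at most $C_0+o(1)$. The time derivatives of $P\xi$ of order less than $n$ vanish at $T_0$. Hence $|\nabla\tilde\xi|_{n-1}\le C\kappa_0+o(1)$.

*Step 2. The velocity.* Let $F=\Theta-\mathbb S(\nabla v)-\bar\rho v\otimes w$, computed from $(\xi,v,w)$. The terms of $M_1(\nabla\xi)\nabla v$ in which $\nabla v$ is the higher-order factor carry a coefficient $C\kappa_0+o(1)$. All other terms of $F$ are bounded in time in the relevant spatial norms. So
$$|\!|\!|F|\!|\!|\le C\kappa_0R+o(1).$$
By Lions' theorem for $V\subset L^2(\bar\rho\,dx)$, we can solve
$$
\int\bar\rho v^*_t\cdot\varphi+\int(\mathbb S(\nabla v^*)+F):\nabla\varphi=0,\qquad\varphi\in V,
$$
with the prescribed value at $T_0$. The coefficients are independent of $t$ and $x'$, and the compatibility conditions hold. So $v^*$ has the prescribed time derivatives at $T_0$, and the energy estimate applies to each $Z^Iv^*$ with $|I|\le k$.

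The normal derivatives are recovered as in (4.18) and (4.21):
$$
|\nabla v^*|_j\lesssim\langle\nabla v^*\rangle_j+\Lambda\langle v^*\rangle_j+|F|_j,
$$
$$
\langle\nabla v^*\rangle_n\lesssim\langle F\rangle_n+\Lambda\big(\|\langle\nabla v^*\rangle_{n+3}\|+\|\langle F\rangle_{n+3}\|\big).
$$
Hence $\|v^*\|_{\mathcal X}\le C_0+C\kappa_0R+o(1)$.

*Step 3. The anelastic part.* Put $w^*=P(v^*-w\cdot\nabla\tilde\xi)$. It has the prescribed time derivatives at $T_0$. Since $\tilde\xi$ is a gradient,
$$\operatorname{curl}w^*=\operatorname{curl}v^*-\sum_i\nabla w_i\times\partial_i\tilde\xi.$$
Lemma 3.1 and the boundedness of $P$ on $L^2(\bar\rho\,dx)$ give $\|w^*\|_{\mathcal X}\le C\|v^*\|_{\mathcal X}+C_0+C\kappa_0R+o(1)$. Choose $\kappa_0$ small, then $R$ large, then $T'$ small. The map $(v,w)\mapsto(v^*,w^*)$ then preserves $\mathcal K$.

*Step 4. The fixed point.* Give $\mathcal K$ the metric of
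$$\|(v,w)\|_0=\|(v,w)\|_{L^2_tH^1}+\|\bar\rho^{1/2}(v,w)\|_{L^\infty_tL^2}.$$
It is complete, by weak lower semicontinuity of $\|\cdot\|_{\mathcal X}$. Let a dot denote the difference corresponding to two elements of $\mathcal K$. The transport equation gives $\|\dot\xi\|_{L^\infty_tH^1}=o(1)\|(\dot v,\dot w)\|_0$. Consequently
$$\|\dot F\|_{L^2_tL^2}\le(C\kappa_0+o(1))\|(\dot v,\dot w)\|_0 .$$
The energy estimate and (3.3) give a bound of the same form for $\|(\dot v^*,\dot w^*)\|_0$. So the map is a contraction.

At the fixed point, apply $P$ to the transport equation. This gives
$$\partial_tP\xi+P(w\cdot\nabla P\xi)=0.$$
Thus $\|\bar\rho^{1/2}P\xi\|$ is constant, and it vanishes at $T_0$. So $\xi=\tilde\xi$ is a gradient. The condition $\xi_3|_{y=1}=0$ is preserved by the transport equation. We have therefore solved (2.2).

The same difference estimate gives uniqueness. The continuity of $\mathcal H+\mathcal L+\mathcal P$ follows from the time continuity in Steps 1 and 2 and from $g\in L^2(0,T)$. ∎

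**Proof of Proposition 2.3.** Let $\mathcal Y_j$ be the Banach space of fields $F$ on $\Omega$ such that $\nabla_h^iN^l\nabla F\in L^\infty$ for $i+l\le j$, and $\nabla_h^iF\in H^1$ for $i\le j+3$. Lemma 3.1, whose proof also applies with $\Lambda$ replaced by $1$, shows that $P$ is bounded on $\mathcal Y_j$.

Starting from $(\epsilon\nabla\Psi,v_0)$, compute the Taylor coefficients at $t=0$ successively from
$$
w=P(v-w\cdot\nabla\xi),\qquad Z_0(\xi/\epsilon)=v-w-w\cdot\nabla\xi,
$$
$$
Z_0v=-\epsilon\,w\cdot\nabla v+\epsilon\bar\rho^{-1}\operatorname{div}\Sigma-\epsilon^{-1}(\nabla\eta)^{-T}\nabla\vartheta .
$$
In the first equation, the newest coefficient of $w$ appears through the operator $F\mapsto F+P(F\cdot\nabla\xi_0)$. For small $\Psi$ this operator is inverted by a Neumann series. The second equation then produces potential fields, and it implies
$$D_t\vartheta=-v_3-\frac y\alpha J^{-1/\alpha}\operatorname{tr}\big(\nabla v(\nabla\eta)^{-1}\big).$$
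By induction, all the coefficients of $\vartheta$ and $v$ vanish outside $K$. Hence the boundary conditions hold, and $\bar\rho^{-1}$ is needed only on $K$.

The function $\vartheta$ depends smoothly on $(\xi,\nabla\xi)$ and vanishes when they do. So the recursion for $(\xi/\epsilon,v,w)$ has bounds independent of $\epsilon$, and each step loses a fixed number of derivatives. For $M$ large and $j\le k$,
$$\|Z_0^j(\xi/\epsilon,v,w)|_{t=0}\|_{\mathcal Y_k}\le C_K\|(\Psi,v_0)\|_{C^M}.$$
The Taylor polynomials show that the datum is admissible. Since $\Lambda|_{t=0}\lesssim1/\epsilon$, the bound for $\mathcal I$ follows. ∎
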